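\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Problem}{Problem}
\newtheorem{Maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{counterexample}[theorem]{Counterexample}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ol}{\overline}

\begin{document}

\title[Deformation of $F$-injectivity for normal singularities]
{Deformation of $F$-injectivity: Failure for normal isolated singularities in every prime characteristic}
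\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $y$ be a regular element in a local ring $R$ of characteristic $p>0$, and suppose that $R/yR$ is an $F$-injective normal domain. Must $R$ be $F$-injective? We show that the answer is negative for every $p$, even if $R/yR$ is an isolated singularity, and that $F$-injectivity can be lost on the nearby fibers as well. Without normality, we obtain counterexamples in dimension three. For each Serre condition on $R/yR$, we determine exactly the dimensions in which $F$-injectivity deforms, both for arbitrary and for perfect residue fields. The earlier counterexample of Schwede and Simpson is non-normal, of dimension four and of characteristic two.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This article is concerned with the deformation problem for $F$-injective rings. A Noetherian local ring $(R,\fm)$ of characteristic $p>0$ is \textit{$F$-injective} if the Frobenius acts injectively on $H^i_\fm(R)$ for every $i$. The following question goes back to Fedder \cite{Fe83}.

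\begin{Problem}\label{Fedder}
Let $y\in\fm$ be a regular element such that $R/yR$ is $F$-injective. Under which hypotheses does it follow that $R$ is $F$-injective?
\end{Problem}

Fedder showed that it suffices for $R$ to be Cohen-Macaulay. Horiuchi, Miller and Shimomoto \cite{HMS14} treated the case where $R/yR$ is $F$-split, as well as the case where $R/yR$ is normal, $\dim R\le 4$ and $R/\fm$ is perfect. Further sufficient conditions are found in \cite{MQ18} and \cite{DSM22}, and the analogue for Du Bois singularities holds in general \cite{KS16}. De Stefani, Polstra and Simpson \cite{DPS25} showed that one of these sufficient conditions, $F$-fullness, may fail for $F$-injective normal domains.

Recently, Schwede and Simpson \cite{SS26} proved that some hypothesis is needed. Their ring is a four-dimensional domain of characteristic $2$ with imperfect residue field, obtained from a section ring of a non-normal scheme. This does not decide the problem for normal rings, in odd characteristic, or in dimension three. Our first result settles these three cases (see Theorem \ref{main}).

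\begin{Maintheorem}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let $2\le t<d$ be integers. There are a local domain $(R,\fm)$, essentially of finite type over $k$, with $\dim R=d$ and $\depth R=t$, and a nonzero element $y\in\fm$, with the following properties.
\begin{enumerate}
\item $R/yR$ is an $F$-injective domain which is regular on its punctured spectrum. If $t\ge3$, then $R/yR$ and $R$ are normal.
\item Neither $R$ nor $R[\frac1y]$ is $F$-injective.
\end{enumerate}
\end{Maintheorem}

No other pair $(d,t)$ can occur for a counterexample. In particular, the Cohen-Macaulay hypothesis of Fedder cannot be relaxed even to $\depth R\ge\dim R-1$. Our second result answers Problem \ref{Fedder} completely in terms of the dimension and Serre's conditions (see Theorem \ref{sharp}). Its affirmative half follows quickly from \cite{Fe83} and \cite{MQ18}; the new half is the sharpness.

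\begin{Maintheorem}
Fix a prime $p$ and integers $n,d\ge1$. Consider the $d$-dimensional local rings $(R,\fm)$, essentially of finite type over a field of characteristic $p$, with a regular element $y\in\fm$ such that $R/yR$ is $F$-injective and satisfies $S_n$.
\begin{enumerate}
\item All of these rings are $F$-injective if and only if $d\le n+1$.
\item All of those with perfect residue field are $F$-injective if and only if $d\le n+2$.
\end{enumerate}
For $n\ge2$, both statements remain true if $R/yR$ is also required to be normal.
\end{Maintheorem}

Thus, in every prime characteristic, the least dimension of a counterexample is as follows.
\begin{center}
\begin{tabular}{l|cc}
 & $R/\fm$ arbitrary & $R/\fm$ perfect\\ \hline
$R/yR$ arbitrary & $3$ & $4$\\
$R/yR$ normal & $4$ & $5$
\end{tabular}
\end{center}

The assertion about $R[\frac1y]$ in Main Theorem 1 has a geometric consequence: $F$-injectivity of the fibers is not an open condition in flat families (see Theorem \ref{family}).

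\begin{Maintheorem}
Over every algebraically closed field $k$ of characteristic $p>0$, there are a flat morphism $\mathcal X\to\mathbb A^1_k$ from an affine variety and a closed subvariety $V\subset\mathcal X$, which dominates $\mathbb A^1_k$ and meets the fiber $\mathcal X_0$, with the following properties. The fiber $\mathcal X_0$ is a normal $F$-injective variety, while for all but finitely many $c\in k$, the fiber $\mathcal X_c$ is not $F$-injective at any point of $V\cap\mathcal X_c$.
\end{Maintheorem}

Our starting point is the counterexample of Shimomoto, Taniguchi and Tavanfar to the deformation of the quasi-Gorenstein property \cite[Counterexample 4.1]{STT20}. They take a Segre product whose lower local cohomology lies in degree zero, and deform it with a parameter which also has degree zero, in such a way that this cohomology does not lift. We apply this idea to a divisorial ideal in a Segre product. The first factor carries a family of curves $D$ in which $H^0(\cO)$ jumps, and the other factors move the jump to the desired cohomological degree.

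Several other ideas are borrowed. The equation of $D$ is an Artin-Schreier equation degenerating to a purely inseparable field extension, which is the device of \cite{SS26}. The failure of cohomological flatness for families of curves goes back to Raynaud \cite{Ra70}, and a similar degeneration of ruled surfaces is used by Koll\'ar in \cite{Ko23}. The sensitivity of $F$-injectivity to imperfect fields is exploited in \cite{En09} and \cite{DPS25}. The passage from a cone over a normal crossing scheme to an isolated singularity is modeled on \cite{Ko13}.

Two further points make the construction work. First, a perturbation of a divisorial ideal by terms of higher degree preserves both the $F$-injectivity of the special fiber and its failure on the total space (Lemma \ref{perturb}). This is how normality is reached. Second, over an imperfect field, the injectivity of the Frobenius on $H^1(\cO)$ of a smooth curve can be destroyed by an \'etale cover (Proposition \ref{curveD}). This accounts for the nearby fibers. The perturbation does not preserve the grading, and we do not know the answer to the following.

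\begin{Problem}
Let $R$ be a finitely generated $\mathbb N$-graded algebra over a field $R_0$, and let $y$ be a homogeneous regular element of positive degree. If $R/yR$ is normal and $F$-injective, is $R$ then $F$-injective?
\end{Problem}

\section{Notation and preliminary lemmas}

All rings are Noetherian of characteristic $p>0$, and $k$ is an algebraically closed field of characteristic $p$. We put
$$
q:=p^2,\qquad \ell:=p+1,\qquad G:=\{\zeta\in k\mid\zeta^\ell=1\}.
$$
Since $p\nmid\ell$, taking $G$-invariants is exact. A ring is $F$-injective if all of its local rings are. For a ring essentially of finite type over $k$, the $F$-injective locus is open, and in particular stable under generization (see \cite{Sc09} and \cite{DM24}).

An additive endomorphism $\theta$ of a module is \textit{$p$-linear} if $\theta(cv)=c^p\theta(v)$. It acts on \v Cech complexes by $\theta(v/c)=\theta(v)/c^p$, hence on local cohomology. For an ideal or an ideal sheaf, we write $F$ for the map $v\mapsto v^p$ and for the maps it induces on cohomology.

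\begin{lemma}\label{perturb}
Let $T$ be an $\mathbb N$-graded domain, and let $\fa$ and $I$ be homogeneous ideals. Let $f=1+u_1+\cdots+u_r$, where $u_e$ is a homogeneous element of degree $e$ in the fraction field of $T$ with $u_eI\subset T$. Fix $i$ such that $H^i_\fa(T)=0$.
\begin{enumerate}
\item $H^i_\fa(T/fI)$ embeds into $H^{i+1}_\fa(I)$. If $F$ is injective on $H^{i+1}_\fa(I)$, then it is injective on $H^i_\fa(T/fI)$.
\item If $H^{i+1}_\fa(T)_{\ge0}=0$ and $H^{i+1}_\fa(I)_{>0}=0$, then there is an injection $H^{i+1}_\fa(I)_0\hookrightarrow H^i_\fa(T/fI)$ which commutes with $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $f^{p-1}=\sum_{e\ge0}\varphi_e$ with $\varphi_e$ homogeneous of degree $e$, so that $\varphi_0=1$. Each $\varphi_e$ is a sum of products of at most $p-1$ of the $u_j$. Hence $\theta_e(v):=\varphi_ev^p$ defines a $p$-linear map $I\to I$. On $H^{i+1}_\fa(I)$, it sends degree $j$ to degree $pj+e$, and $\theta_0=F$. Put $\theta:=\sum_e\theta_e$.

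The sequence $0\to I\xrightarrow{f}T\to T/fI\to0$ gives an exact sequence
$$
0\to H^i_\fa(T/fI)\xrightarrow{\partial}H^{i+1}_\fa(I)\xrightarrow{f}H^{i+1}_\fa(T),
$$
and $\partial F=\theta\partial$ because $(fv)^p=f\theta(v)$.

Let $\eta\in H^{i+1}_\fa(I)$ be nonzero, with lowest homogeneous component $\eta_j$. The component of $\theta(\eta)$ of degree $pj$ is $F(\eta_j)$. So $\theta$ is injective if $F$ is, which proves (1).

In the situation of (2), let $\eta$ have degree zero. Then $f\eta$ lies in degrees $\ge0$, and $\theta(\eta)-F(\eta)$ lies in degrees $>0$, so both vanish. Thus $\partial^{-1}$ is the required injection.
\end{proof}

We say that a divisor on a regular scheme has \textit{simple normal crossings} if at each point it is defined by the product of a part of a regular system of parameters. Its components need not be smooth over the ground field.

\begin{lemma}\label{negative}
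Let $X$ be a smooth projective variety of dimension $n\ge1$ over an $F$-finite field. Let $E$ be a divisor with simple normal crossings and let $\mathcal L$ be an ample line bundle. Then
$$
F:H^n\big(X,\mathcal L^{-j}(-E)\big)\to H^n\big(X,\mathcal L^{-pj}(-E)\big)
$$
is injective for all $j\gg0$.
\end{lemma}

\begin{proof}
Let $z$ be an equation of $E$ in a local ring $(\cO,\fn)$ of $X$. There the map $\cO_X(-E)\to F_*\cO_X(-E)$ is identified with $\cO\to F_*\cO$, $1\mapsto F_*z^{p-1}$. The module $F_*\cO$ is free of finite rank and $z^{p-1}\notin\fn^{[p]}$, so the map splits. Hence its cokernel $\mathcal B$ is locally free. The kernel in question is a quotient of $H^{n-1}(X,\mathcal B\otimes\mathcal L^{-j})$, which is zero for $j\gg0$ by Serre duality and Serre vanishing.
\end{proof}

Next we introduce two curves, indexed by $\delta\in\{0,1\}$. The case $\delta=0$ will give the sharp bounds for perfect residue fields, and the case $\delta=1$ will give the statements on nearby fibers. Let $g,h\in k_\delta[s]$ be polynomials with
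$$
\deg g=2+p\delta,\qquad \deg h=2-\delta,
$$
chosen as follows. For $\delta=0$, we put $k_0:=k$ and take $g,h$ general. For $\delta=1$, all coefficients of $g$ and $h$ are independent indeterminates, and $k_1$ is the field which they generate over $k$. In both cases $gh$ is separable. Let $C\to\PP^1_{k_\delta}$ be the normalization of $\PP^1_{k_\delta}$ in the extension
$$
w^\ell=g(s)/h(s).
$$
This is a tame cyclic cover, totally ramified over the zeros of $gh$. It is unramified elsewhere, as $\deg g-\deg h=\ell\delta$. Thus $C$ is a smooth and geometrically connected projective curve over $k_\delta$, on which $G$ acts by $w\mapsto\zeta w$. We compute cohomology with the affine cover $U_0:=\{s\ne\infty\}$, $U_1:=\{s\ne0\}$ of $C$. Let $H_j$ be the subspace of $H:=H^1(C,\cO_C)$ on which $\zeta$ acts as $\zeta^j$.

\begin{lemma}\label{curveC}
With the above notation, the following hold.
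\begin{enumerate}
\item $H^G=0$. For $1\le j\le p$, we have $\dim H_j=1+(j-1)\delta$ and $F(H_j)\subset H_{\ell-j}$.
\item If $x$ is an indeterminate, then $F$ is injective on $H^1(C_{k_\delta(x)},\cO)=H\otimes_{k_\delta}k_\delta(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $H^G=H^1(\PP^1,\cO)=0$. Let $1\le j\le p$ and put $d_j:=1+(j-1)\delta$. The function $w$ has simple zeros over the zeros of $g$ and simple poles over those of $h$. So the $\zeta^j$-eigenspace of $\cO(U_0)$ is $k_\delta[s]\cdot hw^j$. The function $hw^j$ has poles of order $d_j+1$ over $s=\infty$. Hence the cocycles $hw^j/s^i$ with $1\le i\le d_j$ form a basis of $H_j$. Since $jp=(j-1)\ell+(\ell-j)$, we have
$$
(hw^j)^p=g^{j-1}h^{p-j}\cdot hw^{\ell-j}.
$$
This proves (1).

For (2), it suffices to treat each $H_j$ separately. Let $c_i$ be the coefficient of $s^{pi-1}$ in $g^{j-1}h^{p-j}$. The coefficient of the basis element $hw^{\ell-j}/s$ in $F(\sum_i\lambda_ihw^j/s^i)$ is $\sum_i\lambda_i^pc_i$. So it is enough to show that $c_1,\ldots,c_{d_j}$ are linearly independent over $k_\delta(x)^p$.

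If $\delta=0$, then $d_j=1$. As a polynomial in the coefficients of $g$ and $h$, the element $c_1$ takes the value $1$ at $g=h=s$. Hence it is nonzero for general $g,h$.

If $\delta=1$, then $d_j=j$, and $g^{j-1}h^{p-j}$ has degree $pj+j-2\ge pj-1$ in $s$. All multinomial coefficients in its expansion are prime to $p$, because $j-1<p$ and $p-j<p$. Therefore each $c_i$ is a nonzero polynomial in the indeterminates, with all exponents less than $p$. A monomial in the indeterminates determines the power of $s$ which it accompanies, so distinct $c_i$ have no monomial in common. Monomials with all exponents less than $p$ are linearly independent over $k_1(x)^p$, and the claim follows.
\end{proof}

For $\delta=1$, the curve $C$ is not ordinary, since $\dim H_p>\dim H_1$; this is the obstruction studied by Bouw \cite{Bo01}. So (2) depends on the imperfection of $k_1$.

\section{Deformation of $F$-injectivity}

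We collect here the affirmative cases against which the examples are to be measured. They are known, or follow directly from known results. The first one is the criterion of \cite{HMS14}, in the form given in \cite{MQ18}.

\begin{lemma}\label{surjective}
Let $y$ be a regular element in the maximal ideal of a local ring $(R,\fm)$ such that $R/yR$ is $F$-injective. If multiplication by $y$ is surjective on $H^i_\fm(R)$ for all $i$, then $R$ is $F$-injective.
\end{lemma}

\begin{proof}
The connecting map identifies $H^{i-1}_\fm(R/yR)$ with $0:_{H^i_\fm(R)}y$, and it carries $F$ to $y^{p-1}F$. Hence the kernel of $F$ on $H^i_\fm(R)$ has no nonzero element killed by $y$. Being an $\fm$-power torsion submodule, it is zero.
\end{proof}

We also need \cite[Theorem 1.2]{MQ18}.

\begin{theorem}[Ma-Quy]\label{MaQuy}
Let $(R,\fm)$ be a local ring with perfect residue field, and let $y\in\fm$ be a regular element such that $H^i_\fm(R)/yH^i_\fm(R)$ has finite length for all $i$. If $R/yR$ is $F$-injective, then so is $R$.
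\end{theorem}

\begin{proposition}\label{positive}
Let $(R,\fm)$ be a $d$-dimensional quotient of a Gorenstein local ring. Let $y\in\fm$ be a regular element such that $R/yR$ is $F$-injective and satisfies $S_n$. Then $R$ is $F$-injective in each of the following cases.
\begin{enumerate}
\item $\depth R=d$ or $\depth R=1$.
\item $d\le n+1$.
\item $d\le n+2$ and $R/\fm$ is perfect.
\end{enumerate}
\end{proposition}

\begin{proof}
If $R$ is Cohen-Macaulay, then Lemma \ref{surjective} applies; this is Fedder's theorem. It covers (2). It also covers (1), since an $F$-injective local ring is reduced, and hence is a field if its depth is zero.

For (3), write $R$ as a quotient of a Gorenstein local ring $P$ and put $E^j:=\Ext^j_P(R,P)$. Let $\fp\ne\fm$ be a prime containing $y$. Then $\dim(R/yR)_\fp\le n$, so $R_\fp$ is Cohen-Macaulay. Thus $E^j_\fp$ is zero or a canonical module of $R_\fp$, and $y$ is a nonzerodivisor on it. It follows that $0:_{E^j}y$ has finite length for all $j$. By local duality, Theorem \ref{MaQuy} applies.
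\end{proof}

\section{Failure of deformation of $F$-injectivity}

Fix $\delta\in\{0,1\}$ and integers $2\le t<d$. With new indeterminates $a$ and $y$, put
$$
K:=k_\delta(a),\qquad A:=K[y]_{(y)},\qquad Q:=K(y),\qquad \varepsilon:=y^q.
$$
For an $A$-scheme $X$, we denote the closed fiber by $X_0$ and the generic fiber by $X_Q$.

We begin with a ruled surface over $C_A$. The cocycle $\xi:=hw/s$ spans $H_1$. By Lemma \ref{curveC}, we have $F^2[\xi]=\gamma[\xi]$ for some nonzero $\gamma\in k_\delta$. So we can write
$$
\xi^q-\gamma\xi=b_0-b_1,\qquad b_i\in\cO(U_i).
$$
Since $q\equiv1\pmod\ell$, we may take $b_0$ and $b_1$ in the $\zeta$-eigenspace. Let $W\to C_A$ be the $\PP^1$-bundle obtained by gluing the schemes $U_i\times_{k_\delta}\PP^1_A$, with affine coordinates $x_i$, by
$$
x_0=x_1+\varepsilon\xi.
$$
Let $\Sigma\subset W$ be the section at infinity. The two expressions
$$
\Phi:=x_i^q-\gamma\varepsilon^{q-1}x_i-\varepsilon^qb_i\qquad(i=0,1)
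$$
agree on the overlap, and so define a regular function on $W\setminus\Sigma$. The action of $G$ lifts to $W$ by $x_i\mapsto\zeta x_i$, and then $\Phi\mapsto\zeta\Phi$. Define
$$
D:=\{\Phi=a\}\subset W\setminus\Sigma.
$$
It is finite and flat of degree $q$ over $C_A$. In particular, it is a Cartier divisor on $W$ which is flat and projective over $A$.

\begin{proposition}\label{curveD}
The family $D$ has the following properties.
\begin{enumerate}
\item $D_0$ is regular, and $F$ is injective on $H^i(D_0,\cO)$ for all $i$.
\item The action $F(\mu\otimes c)=F(\mu)\otimes c^p$ on $H^1(D,\cO)\otimes_AQ/A$ is not injective.
\item If $\delta=1$, then $F$ is not injective on $H^1(D_Q,\cO)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Modulo $\varepsilon$, we have $x_0=x_1=:x$ and $\Phi=x^q$. Hence $D_0=C_{K'}$, where $K':=K[x]/(x^q-a)=k_\delta(x)$. Thus $H^0(D_0,\cO)=K'$ is a field, and (1) follows from Lemma \ref{curveC}(2).

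We prove (2). Let $M:=H^1(D,\cO)$, a finitely generated $A$-module, and let $M'$ be its torsion submodule. The pullback $\xi_D\in M$ of $[\xi]$ belongs to $M'$, because $\varepsilon\xi=x_0-x_1$ is a coboundary on $D$. Since $D$ is covered by two affine open sets, $H^1$ commutes with base change. So
$$
M/\varepsilon M=H\otimes_{k_\delta}(A/\varepsilon A)[x]/(x^q-a),\qquad M/yM=H\otimes_{k_\delta}K'.
$$
The module $0:_My$ is the cokernel of $H^0(D,\cO)\to H^0(D_0,\cO)=K'$, and the image of this map contains $K$. Therefore
$$
\dim_KM'/yM'=\dim_K(0:_My)\le q-1.
$$
The $q$ classes $[\xi]\otimes x^i\in M/yM$ with $0\le i<q$ are linearly independent over $K$. So one of them is outside the image of $M'$. For this $i$, let $\mu\in M$ be a lift of $[\xi]\otimes x^i\in M/\varepsilon M$. Then $\mu\notin M'+yM$, which means that $\mu\otimes y^{-1}$ is nonzero in $M\otimes Q/A=(M/M')\otimes Q/A$. On the other hand,
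$$
F^2(\mu)\equiv\gamma a^i\xi_D\pmod{\varepsilon M}.
$$
Hence $F^2(\mu)\in M'+y^qM$, and $F^2(\mu\otimes y^{-1})=F^2(\mu)\otimes y^{-q}=0$.

We prove (3). As $\gamma\varepsilon\ne0$, the roots of $X^q-\gamma\varepsilon^{q-1}X$ in an algebraic closure $\ol Q$ form a group isomorphic to $(\mathbb Z/p)^2$, and $D_{\ol Q}\to C_{\ol Q}$ is a torsor under this group. A connected component $D'$ of $D_{\ol Q}$ is then an \'etale Galois cover of $C_{\ol Q}$ with group $\Gamma\subset(\mathbb Z/p)^2$. By the Hochschild-Serre spectral sequence, the kernel of $H\otimes\ol Q\to H^1(D',\cO)$ is $H^1(\Gamma,\ol Q)=\Hom(\Gamma,\ol Q)$, which has dimension at most $2$.

Hence the kernel of $H\otimes Q\to H^1(D_Q,\cO)$ has dimension at most $2$. It contains the nonzero classes $[\xi]\in H_1$ and $F[\xi]\in H_p$, so it is spanned by them. Since $\dim H_p=p\ge2$, we can choose $z\in H_p$ which is not a multiple of $F[\xi]$. The pullback of $z$ to $D_Q$ is nonzero. It is killed by $F$, because $F(z)\in H_1=k_1[\xi]$.
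\end{proof}

The $G$-translates $\{\Phi=\zeta a\}$ of $D$ are disjoint from each other and from $\Sigma$. Let $B\subset W$ be the sum of $\Sigma$ and these $\ell$ divisors. Let $\Lambda\subset\PP^{t-2}_A$ be the sum of the coordinate hyperplanes, which is empty if $t=2$. Put
$$
Y:=W\times_A\PP^{t-2}_A\times_A\PP^{d-t-1}_A,\qquad Z:=\mathrm{pr}_1^*B+\mathrm{pr}_2^*\Lambda,
$$
with $G$ acting through the first factor. Then $Y$ is smooth and projective over $A$, with geometrically integral fibers of dimension $d-1$. The divisor $Z$ is $G$-stable and flat over $A$. Since $B_0$ is regular, $Z_0$ has simple normal crossings.

\begin{lemma}\label{shift}
We have $H^i(Y,\cO_Y)^G=0$ for $i>0$. For all $i$, there are isomorphisms
$$
H^i\big(Y,\cO_Y(-Z)\big)^G\cong H^{i-t+1}(D,\cO_D)
$$
which commute with $F$. The same statements hold for $Y_0$, $Z_0$ and $D_0$.
\end{lemma}

\begin{proof}
The first assertion follows from $H^i(Y,\cO_Y)=H^i(C,\cO_C)\otimes A$ and $H^G=0$. For the second, consider the exact sequence
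$$
0\to\cO_W(-B)\to\cO_W(-\Sigma)\to\bigoplus_{\zeta\in G}\cO_{\zeta D}\to0,
$$
which is compatible with $G$ and $F$. The middle term has no cohomology, since it has degree $-1$ on the fibers of $W\to C_A$. The group $G$ permutes the summands on the right simply transitively. So $H^i(W,\cO_W(-B))^G\cong H^{i-1}(D,\cO_D)$.

The cohomology of $\cO(-\Lambda)$ on $\PP^{t-2}_A$ is free of rank one and lies in degree $t-2$. It is generated by the \v Cech cocycle $1$ on the intersection of the standard charts, which is fixed by $F$. The K\"unneth formula now gives the result. The proof on the closed fiber is identical.
\end{proof}

Choose a $G$-linearized ample line bundle on $W$, and let $\mathcal L$ be its exterior product with $\cO(1)$ on the two projective spaces. Let $L$ be $\mathcal L^{\ell\nu}$, with its linearization twisted by a faithful character of $G$. By Serre vanishing, Serre duality and Lemma \ref{negative}, we can take $\nu$ so large that the following hold for all $j>0$ and $e\in\{-1,0,1\}$.
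\begin{enumerate}
\item[(a)] $H^i(Y,L^j(eZ))=0$ and $H^i(Y_0,L^j(eZ_0))=0$ for $i>0$.
\item[(b)] $H^i(Y_0,L^{-j}(eZ_0))=0$ for $i<d-1$.
\item[(c)] $F$ is injective on $H^{d-1}(Y_0,L^{-j}(-Z_0))$.
\end{enumerate}
The section ring of $L$ is a Segre product over $A$, in which $y$ has degree zero. We take invariants and define
$$
T:=\bigoplus_{j\ge0}H^0(Y,L^j)^G,\quad I:=\bigoplus_{j>0}H^0\big(Y,L^j(-Z)\big)^G,\quad N:=\bigoplus_{j>0}H^0\big(Y,L^j(Z)\big)^G.
$$
Then $T$ is a finitely generated graded domain over $A$, with degree zero part $A$. The ideal $I$ lies in $T_+$, and $N$ is a fractional ideal with $NI\subset T$. Put $\fm:=yT+T_+$. By (a), the reductions $\ol T,\ol I,\ol N$ modulo $y$ are given by the same formulas on $Y_0$. In particular, $\ol T$ is a domain of dimension $d$ and $\ol I$ is an ideal of it.

\begin{lemma}\label{cone}
With the above notation, the following hold.
\begin{enumerate}
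\item $\ol T_\fm$ and $T_\fm$ are Cohen-Macaulay, of dimension $d$ and $d+1$ respectively.
\item For all $i$, the modules $H^i_\fm(\ol T)$, $H^i_{T_+}(T)$, $H^i_\fm(T)$ vanish in degrees $\ge0$, and the modules $H^i_\fm(\ol I)$, $H^i_{T_+}(I)$, $H^i_\fm(I)$ vanish in degrees $>0$.
\item $H^i_\fm(\ol I)=0$ for $i<t$, and $H^t_\fm(\ol I)_0\ne0$. Moreover, $F$ is injective on $H^i_\fm(\ol I)$ for all $i$.
\item $F$ is not injective on $H^{t+2}_\fm(I)_0$. If $\delta=1$, then it is not injective on $H^{t+1}_{T_+}(I\otimes_AQ)_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The modules $T$ and $I$ are the invariants of $\bigoplus_{j\in\mathbb Z}H^0(Y,L^j)$ and $\bigoplus_{j\in\mathbb Z}H^0(Y,L^j(-Z))$, since the omitted summands are zero. Hence $H^i_{T_+}(T)=H^i_{T_+}(I)=0$ for $i\le1$. For $i\ge2$, we have
\begin{equation}\label{local}
H^i_{T_+}(T)=\bigoplus_{j\in\mathbb Z}H^{i-1}(Y,L^j)^G,\qquad
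H^i_{T_+}(I)=\bigoplus_{j\in\mathbb Z}H^{i-1}\big(Y,L^j(-Z)\big)^G,
\end{equation}
compatibly with $F$. The same formulas on $Y_0$ compute $H^i_\fm(\ol T)$ and $H^i_\fm(\ol I)$. By Lemma \ref{shift},
\begin{equation}\label{degreezero}
H^i_{T_+}(I)_0\cong H^{i-t}(D,\cO),\qquad H^i_\fm(\ol I)_0\cong H^{i-t}(D_0,\cO).
\end{equation}
For $E=T$ or $E=I$, we also have the graded exact sequence
\begin{equation}\label{invert}
H^{i-1}_{T_+}(E)\to H^{i-1}_{T_+}(E)\otimes_AQ\to H^i_\fm(E)\to H^i_{T_+}(E),
\end{equation}
which commutes with $F$.

By (a), (b) and Lemma \ref{shift}, we have $H^i_\fm(\ol T)=0$ for $i<d$. This gives (1), as $y$ is regular on $T$. Assertion (2) follows from (a), Lemma \ref{shift}, \eqref{local} and \eqref{invert}.

By (a) and (b), the module $H^i_\fm(\ol I)$ is concentrated in degree zero for $i<d$. So the first sentence of (3) follows from \eqref{degreezero}. The map $F$ multiplies degrees by $p$. It is injective in degree zero by Proposition \ref{curveD}(1), and in negative degrees by (c). This proves (3).

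Finally, \eqref{degreezero} and \eqref{invert} show that $H^1(D,\cO)\otimes Q/A$ embeds into $H^{t+2}_\fm(I)_0$, and that $H^{t+1}_{T_+}(I\otimes Q)_0\cong H^1(D_Q,\cO)$. So (4) follows from Proposition \ref{curveD}(2) and (3).
\end{proof}

It remains to move the divisor $V(I)$ to one whose closed fiber is smooth away from the vertex.

\begin{counterexample}\label{ring}
Let $X:=\Spec(\ol T)\setminus V(\ol T_+)$. This is the quotient by $G$ of the $\mathbb G_m$-bundle over $Y_0$ attached to $L$. If $\zeta\ne1$ fixes a geometric point of $Y_0$, then it acts trivially on the fiber of $\mathcal L^\ell$ there, and hence nontrivially on the fiber of $L$. So $G$ acts freely on the $\mathbb G_m$-bundle. Consequently, $X$ is smooth and geometrically integral of dimension $d$ over $K$. By descent, $\ol I$ and $\ol N$ define mutually inverse line bundles on $X$.

Choose generators $v_i$ of the $\ol T$-module $\ol N$ and generators $z_j$ of the $K$-algebra $\ol T$. The elements $1$, $v_i$ and $z_jv_i$ are sections of the line bundle defined by $\ol N$. They give an immersion of $X$ into a projective space, since the $v_i$ have no common zero on $X$ and the $z_j$ give an immersion into an affine space. As $K$ is infinite and $d\ge3$, Bertini's theorem \cite[\S6]{Jo83} shows that a general $K$-linear combination of these sections has a smooth and geometrically irreducible zero scheme in $X$. After scaling, this combination is $\ol f=1+\ol u$ with $\ol u\in\ol N$. Its zero scheme is defined on $X$ by the ideal $\ol f\,\ol I$. Lift $\ol u$ to $u\in N$, put $f:=1+u$, and define
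$$
R:=(T/fI)_\fm.
$$
Since $fI\subset T_+$, this is a local ring with residue field $K$, essentially of finite type over $k$. The ideal $\fp:=T_+R$ is prime, with $R/\fp=A$.
\end{counterexample}

The case $\delta=1$ of the next theorem is Main Theorem 1.

\begin{theorem}\label{main}
The ring $R$ of Counterexample \ref{ring} is a domain of dimension $d$ and depth $t$, and $y\ne0$ in $R$. Moreover:
\begin{enumerate}
\item $R/yR$ is an $F$-injective domain which is regular on its punctured spectrum. If $t\ge3$, then $R/yR$ and $R$ are normal.
\item $R$ is not $F$-injective.
\item If $\delta=1$, then $R_\fp$, and hence $R[\frac1y]$, is not $F$-injective.
\end{enumerate}
\end{theorem}

\begin{proof}
The reduction of $f:I\to T$ modulo $y$ is $\ol f:\ol I\to\ol T$, which is injective because $\ol T$ is a domain and $\ol f\ne0$. By the snake lemma, $y$ is regular on $R$, and $R/yR=(\ol T/\ol f\,\ol I)_\fm$. This ring has dimension at most $d-1$.

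By Lemma \ref{cone}(1) and (2), both parts of Lemma \ref{perturb} apply to $\ol T$, $\ol I$, $\ol f$ and $\fa=\ol T_+$, for every $i\le d-1$. Together with Lemma \ref{cone}(3), they show that $R/yR$ is $F$-injective, that $H^i_\fm(R/yR)=0$ for $i<t-1$, and that $H^{t-1}_\fm(R/yR)\ne0$. Thus $\depth R/yR=t-1\ge1$.

Away from the vertex, $\Spec(\ol T/\ol f\,\ol I)$ is smooth and irreducible of dimension $d-1$, and we have just seen that the vertex is not an associated point. So $R/yR$ is a domain of dimension $d-1$ which is regular on its punctured spectrum. If $t\ge3$, it is normal by Serre's criterion. Being a domain and being normal both lift from $R/yR$ to $R$. This proves (1) and the assertions preceding it.

Since $t+1\le d$, we have $H^{t+1}_\fm(T)=0$. By Lemma \ref{cone}(2) and Lemma \ref{perturb}(2), there is an injection
$$
H^{t+2}_\fm(I)_0\hookrightarrow H^{t+1}_\fm(R)
$$
commuting with $F$. So (2) follows from Lemma \ref{cone}(4).

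Finally, the local ring of $T\otimes_AQ$ at its vertex is a $d$-dimensional localization of $T_\fm$. It is Cohen-Macaulay, so $H^t_{T_+}(T\otimes Q)=0$. Applying Lemma \ref{perturb}(2) to $T\otimes Q$, we get an injection
$$
H^{t+1}_{T_+}(I\otimes Q)_0\hookrightarrow H^t_{\fp R_\fp}(R_\fp)
$$
commuting with $F$. As $y\notin\fp$, assertion (3) also follows from Lemma \ref{cone}(4).
\end{proof}

\section{Construction of examples over algebraically closed fields}

The residue field in Theorem \ref{main} is imperfect. By Theorem \ref{MaQuy}, this cannot be avoided as long as $R/yR$ is an isolated singularity. We now pass to closed points of varieties, at the cost of raising the dimension by the transcendence degree of $K$.

\begin{lemma}\label{spread}
Let $R$ be as in Theorem \ref{main}. There are a finitely generated $k$-subalgebra $S\subset R$ containing $y$ and a prime $\fn\subset S$ with $R=S_\fn$, such that $S/yS$ is an $F$-injective domain which satisfies $S_{t-1}$ and is normal if $t\ge3$. If $\delta=0$, then $\dim S=d+1$.
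\end{lemma}

\begin{proof}
Write $R=S_\fn$ with $S$ finitely generated over $k$ and $y\in S$. The ring $R/yR$ has depth $t-1$ and is regular on its punctured spectrum, so it satisfies $S_{t-1}$. Thus $S/yS$ has all of the required properties after localization at $\fn$. The $F$-injective, normal and $S_{t-1}$ loci are open, and only one associated prime of $S/yS$ lies in $\fn$. So it suffices to invert one element of $S\setminus\fn$. Finally, $\dim S=d+\operatorname{trdeg}_kK$, and $K=k(a)$ when $\delta=0$.
\end{proof}

The following theorem and Proposition \ref{positive} together prove Main Theorem 2.

\begin{theorem}\label{sharp}
Let $n\ge1$ and $e\ge n+2$. There are an $e$-dimensional local domain $R'$, essentially of finite type over $k$ and not $F$-injective, and a nonzero nonunit $y\in R'$, such that $R'/yR'$ is an $F$-injective domain which satisfies $S_n$ and is normal if $n\ge2$. If $e\ge n+3$, then $R'$ can be chosen with residue field $k$.
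\end{theorem}

\begin{proof}
For the first assertion, apply Theorem \ref{main} with $t=n+1$ and $d=e$. If $e\ge n+3$, take instead $\delta=0$, $t=n+1$ and $d=e-1$, and let $S$ and $\fn$ be as in Lemma \ref{spread}. Let $R'$ be the localization of $S$ at a maximal ideal containing $\fn$. It has dimension $e$ and residue field $k$, and $R'/yR'$ has the stated properties. Its localization $S_\fn=R$ is not $F$-injective, so neither is $R'$.
\end{proof}

We finish with the proof of Main Theorem 3.

\begin{theorem}\label{family}
Take $\delta=1$ and $3\le t<d$, and let $S$ be as in Lemma \ref{spread}. Put $\mathcal X:=\Spec(S)$ and $V:=V(\fp\cap S)$. Then $y:\mathcal X\to\mathbb A^1_k$ is flat, $\mathcal X_0$ is a normal $F$-injective variety, and $V$ meets $\mathcal X_0$ and dominates $\mathbb A^1_k$. For all but finitely many $c\in k$, the set $V\cap\mathcal X_c$ is nonempty and $\mathcal X_c$ is not $F$-injective at any of its points.
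\end{theorem}

\begin{proof}
The ring $S$ is a domain containing $k[y]$, so it is flat over $k[y]$. The assertion on $\mathcal X_0$ is part of Lemma \ref{spread}. We have $\fn\in V\cap\mathcal X_0$. Since $R/\fp=A$ contains $k[y]$, the variety $V$ dominates $\mathbb A^1_k$, and hence meets all but finitely many closed fibers. By Theorem \ref{main}(3), $\mathcal X$ is not $F$-injective at the generic point of $V$, and therefore not at any point of $V$.

Write $S$ as a quotient of a polynomial ring $P$ over $k$. The modules $\Ext^j_P(S,P)$ have finitely many associated primes altogether, and each of these contains $y-c$ for at most one $c\in k$. For every other $c$, the element $y-c$ is a nonzerodivisor on all of these modules. Fix such a $c$, and let $\mathfrak q\in V\cap\mathcal X_c$. By local duality, multiplication by $y-c$ is surjective on every $H^i_{\mathfrak qS_{\mathfrak q}}(S_{\mathfrak q})$. If $\mathcal X_c$ were $F$-injective at $\mathfrak q$, then $S_{\mathfrak q}$ would be $F$-injective by Lemma \ref{surjective}. This is a contradiction.
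\end{proof}

\end{document}
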